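# The exact tunneling exponent of a mixed regular-chaotic barrier

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

### 1.1 The tunneling action of an integrable system

When the classical motion is integrable, the exponential order of a tunneling rate is a classical quantity. For the pendulum $p^2/2-K\cos q$, the ground states of neighbouring wells are coupled with an amplitude of order $\exp(-8\sqrt K/\hbar)$, where $8\sqrt K$ is the JWKB integral under the barrier.

The same number can be read off from the orbits inside a well. Let $(I,\theta)$ be action-angle variables, and let $\sigma(I)$ be the distance from the real $\theta$ axis to the nearest singularity of the orbit. The singularity lies at half the imaginary time needed to cross the barrier, and this crossing time is minus the energy derivative of the JWKB integral. Hence

$$8\sqrt K=2\int\sigma(I)\,dI .\tag{1}$$

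### 1.2 Chaos- and resonance-assisted tunneling

In a mixed system, tunneling is modified by chaotic states [2] and by nonlinear resonances [3]. Building on Ref. [4], Schlagheck, Mouchet and Ullmo [1] combined the two effects into a prescription for the geometric mean of the tunneling rate. It multiplies perturbative couplings across a few selected resonances, neglects interference between pathways, and models the chaotic sea by a random matrix. It agrees well with quantum data for the kicked rotor. Its authors left a formal semiclassical theory as an open problem.

Later work treated a dominant resonance nonperturbatively, within an integrable approximation [5,6]. Complex orbits describe the dynamics at fixed time [7], but their number grows rapidly with time. The present situation is reviewed in Ref. [8]. On the rigorous side, quasimodes on KAM tori are known with stretched-exponential errors [9]. I know of no published result that determines the semiclassical exponent of coherent tunneling through a nonintegrable KAM barrier.

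### 1.3 The role of natural boundaries

Complexified KAM circles end at natural boundaries [10], which obstruct the instanton construction [3,7]. The right-hand side of Eq. (1) nevertheless keeps its meaning. We shall prove that it gives the exact exponent for tunneling in momentum through the KAM barrier of the kicked rotor, a process studied numerically in Ref. [11].

The evolution operator on $L^2(\mathbb R/2\pi\mathbb Z)$ is

$$U=FQ,\qquad F=e^{-ip^2/2\hbar},\qquad Q=e^{iK\cos q/\hbar},$$

with $\hbar=2\pi/N$ and $N$ even. The classical map is $\mathcal T(p,q)=(p',q+p')$ with $p'=p-K\sin q$.

By an *invariant circle* we mean a continuous curve $x(\theta)=(p(\theta),q(\theta))$, with $p$ and $q-\theta$ periodic, such that $\mathcal Tx(\theta)=x(\theta+\omega)$ and $\omega/2\pi$ is irrational. We give $q-\theta$ zero mean and label the circle by $I=\oint p\,dq/2\pi$. Let $\sigma(I)$ be the half-width of the largest strip in which $q(\theta)$ is holomorphic. Put $\sigma(I)=0$ if there is no analytic circle of action $I$, and define

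$$S=\int_0^{2\pi}\sigma(I)\,dI .\tag{2}$$

Let $\Pi_0$ project on $p\le0$ and $\Pi_L$ on $p\ge2\pi L$, for integers $L\ge1$. The transmission across $L$ momentum cells, at time $t$ or at quasienergy phase $\varphi$, is

$$\mathcal A_L(t)=\|\Pi_LU^t\Pi_0\|,\qquad T_L(\varphi)=\min\big\{1,\|\Pi_L(1-e^{i\varphi}U)^{-1}\Pi_0\|\big\},$$

with $T_L=1$ where the inverse does not exist. As in Ref. [1], we use the geometric mean, here $\langle T_L\rangle_g=\exp\int_0^{2\pi}\ln T_L\,d\varphi/2\pi$.

**Theorem.** *Fix any $K>0$. Then $S$ is finite, and for each $\varepsilon>0$ there is a constant $C$ such that, for all $L$,*

$$(S-\varepsilon)L-C\le\liminf_{\hbar\to0}\big(-\hbar\ln\langle T_L\rangle_g\big)\le\limsup_{\hbar\to0}\big(-\hbar\ln\langle T_L\rangle_g\big)\le S(L+1).\tag{3}$$

*The same holds with $\langle T_L\rangle_g$ replaced by $\max_{t\le t_\hbar}\mathcal A_L(t)$, whenever $t_\hbar\to\infty$ at most like a power of $1/\hbar$.*

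The tunneling action per cell is therefore exactly $S$. All resonances and all interference effects are included. No noise, random perturbation or genericity assumption is needed. The theorem concerns transmission through the barrier; the splitting of an individual island doublet is not determined here.

Section 2 proves the left inequality and Section 3 the right one. The central step is Section 3.1, which controls interference uniformly in time. Section 4 draws some consequences, and Section 5 states the limitations.

Several tools come from elsewhere: complex deformations of phase space [12], Newton correction of approximate representations [13], and norms built from all products of given operators [14]. Poisson–Jensen estimates were used for lower bounds on magnetic tunneling in Ref. [15]. Standard semiclassical calculus [17] is used throughout.

## 2 The barrier formed by the invariant circles

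### 2.1 Complex invariant circles

By Birkhoff's theorem, invariant circles are Lipschitz graphs. Distinct ones are disjoint, and the twist makes $\omega$ increase strictly with $I$. The superlevel sets of $\sigma$ are continuous images of Borel sets of parametrizations, hence measurable. We need three further facts.

**(a) The width $\sigma$ is bounded.** Let $\mu(y)\ge y$ be the maximum of $|\mathrm{Im}\,q|$ on $|\mathrm{Im}\,\theta|\le y$. Cauchy's estimate for $q'$ and the equation

$$q(\theta+\omega)-2q(\theta)+q(\theta-\omega)=-K\sin q(\theta)$$

give $K\sinh\mu(y)\le C\mu(y+r)/r$ for $r\le1\le y$ and $y+r<\sigma$. Choose $y_0\geq 1$ with $K\sinh y\ge2Cy^2$ for $y\ge y_0$. Beyond $y_0$, each step $r=1/\mu(y)$ at least doubles $\mu$. The steps sum to at most $2/y_0$, so $\sigma\le y_0+2/y_0$.

**(b) Almost every action with $\sigma>0$ has a Diophantine frequency.** Mather's minimal mean action $\beta(\omega)$ is convex, is attained on an invariant circle, and satisfies $\beta'(\omega)=I$ there [16]. Using an analytic $q(\theta)$ as a trial function at a nearby frequency $\omega'$ gives

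$$\beta(\omega')\le\beta(\omega)+I(\omega'-\omega)+C(\omega'-\omega)^2 .$$

Convexity then yields $|I'-I|\le C|\omega'-\omega|$. A null set of such frequencies thus corresponds to a null set of actions.

**(c) The strips are embedded and disjoint, and meet real phase space only in their circles.** Here $p$ and $q$ are taken modulo $2\pi$. Along the orbit of $x(\theta)$, the mean advance of $q$ is $\omega$ and the mean of $\mathrm{Im}\,q$ is $\mathrm{Im}\,\theta$. A point therefore determines its circle and $\mathrm{Im}\,\theta$. A coincidence $x(\theta+d)=x(\theta)$ spreads along a dense orbit and forces $d\in2\pi\mathbb Z$. A zero of $x'$ would spread in the same way.

If $S=0$, the left inequality in (3) is trivial, so assume $S>0$ and take $\varepsilon$ small. By (b) we can choose a compact set $\mathcal C\subset(0,2\pi)$ of actions, a locally constant function $y(I)>0$ on it, and $\varepsilon_0>0$ such that:

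- the frequencies satisfy a common Diophantine condition;
- the functions $q-\theta$ are holomorphic and uniformly bounded on $|\mathrm{Im}\,\theta|\le y(I)+\varepsilon_0$;
- $\int_{\mathcal C}y\,dI>S-\varepsilon$.

We extend $\mathcal C$ periodically and allow $\varepsilon_0$ to decrease finitely many times. By Montel's theorem the circles depend continuously on $I\in\mathcal C$, so the constants below are uniform.

Near each strip, use the chart $x(\theta)+Jn(\theta)$, where $n$ is holomorphic, periodic, real for real $\theta$, and satisfies $dp\wedge dq(n,x')=1$. It exists by (c). In this chart

$$\mathcal T(\theta,J)=\big(\theta+\omega+O(J),\ J+O(J^2)\big).$$

For a nearby action $I'=I+D$ in $\mathcal C$ and $|J'|\le2|D|$, the two charts are related by

$$\theta=\theta'+\theta_0+O(D),\qquad J=J'+D+o(D),\qquad\theta_0\in\mathbb R .\tag{4}$$

To see this, write the second circle in the first chart as $(\theta'+\alpha(\theta'),g(\theta'))$. Invariance gives $g(\theta'+\omega')-g(\theta')=O(g^2)$. The Diophantine condition and the three-lines theorem give, for suprema on strips and a small fixed $\eta$,

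$$\|g-\bar g\|_y\le C\|g\|_{y+\eta}^2\le C\|g\|_y^{3/2},$$

where $\bar g$ is the mean. Comparing areas, $g=D+o(D)$. The invariance equation for $\alpha$ then gives $\alpha=\theta_0+O(D)$. Finally, $\partial J/\partial J'=1+o(1)$ by the normalization of $n$.

### 2.2 A staircase constant of motion

In this section $M$ is an exponent that can be made arbitrarily large by carrying the expansions further.

Conjugation by $U$ acts on Weyl symbols as a formal series $\mathcal Uf=(f+\hbar^2D_1f+\cdots)\circ\mathcal T$, where the $D_i$ are differential operators with entire coefficients. The involution $\mathcal R(p,q)=(p,p-q)$ comes from an antiunitary time reversal, so $\mathcal R\mathcal U\mathcal R=\mathcal U^{-1}$. It preserves each circle, reverses $\theta$, and preserves $J$ to first order.

Near each strip there is a formal invariant $a=J+\cdots$, in powers of $J$ and $\hbar^2$, with coefficients holomorphic in $\theta$. To construct it, start from $(J+J\circ\mathcal R)/2$ and order terms first by their power of $\hbar$ and then by their power of $J$.

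If $a$ is symmetric under $\mathcal R$, the error $e=\mathcal Ua-a$ satisfies $e\circ\mathcal R=-\mathcal U^{-1}e$. Its leading term $\hbar^{2i}J^kr(\theta)$ therefore has zero mean. Solve $b(\theta+\omega)-b(\theta)=-r(\theta)$ and add the symmetrization of $\hbar^{2i}J^kb$ to $a$. This removes the leading error. After truncation,

$$\mathcal Ua-a=O(|J|^M+\hbar^M).$$

From now on $J$ denotes the $\hbar^0$ part of $a$, and $\theta$ the angle of its Hamiltonian flow, whose frequency is $\nu(J)=1+O(J)$. Equation (4) is unaffected.

Put $\delta=\hbar^\gamma$, where $\gamma>0$ is a small absolute constant. Choose $I_j\in\mathcal C$ greedily in one period, with spacings at least $(1+\varepsilon)\delta$, so that the intervals $[I_j,I_j+(1+\varepsilon)\delta]$ cover $\mathcal C$. Repeat them periodically. By (4), the *layers* $0\le J\le\delta$ in the corresponding charts are disjoint.

Let $\chi$ be a smooth step of height $1-\varepsilon$, with $0\le\chi'\le1$ and $\chi'$ supported in $(0,1)$. Set $w_j(J)=y(I_j)\,\delta\,\chi(J/\delta)$.

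For a polynomial $w$, the symbol of $w(\mathrm{Op}\,a)$ has the form

$$w_\star(a)=w(a)+\sum_{r\ge1}\hbar^{2r}\sum_{1\le k\le4r}w^{(k)}(a)\,Q_{rk}[a],$$

with universal differential polynomials $Q_{rk}$ [18]. We take this as the definition for smooth $w$. The identity $\mathcal Uw_\star(a)=w_\star(\mathcal Ua)$ holds for polynomials. At each order it involves only finitely many derivatives of $w$ at one point, so it holds for smooth $w$ too.

Let $h$ be the truncated series $w_{j\star}(a_j)$ plus a constant in layer $j$, and constant between layers, with the constants chosen to make $h$ smooth. Then $H=\mathrm{Op}\,h$ satisfies

$$U^{-1}HU=H+O(\hbar^M),\qquad h(p+2\pi,q)=h(p,q)+S_\hbar,\qquad S_\hbar\ge S-O(\varepsilon).\tag{5}$$

### 2.3 Evolution in imaginary time

We now evolve $X=e^{iq}$ and $Y=e^{ip}$ under $H$. We work with symbols whose derivatives of order $k$ are $O(\hbar^{-\gamma k})$. In layer $j$, the truncated Heisenberg equation reads

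$$\partial_\tau f=w_j'(J)\,\nu(J)\,\partial_\theta f+\mathcal Df .$$

The differential operator $\mathcal D$ is supported inside the layer. Its coefficients are smooth in $J$ and holomorphic in $\theta$. It gains a factor $\hbar^{2-C\gamma}\le\hbar$ in our symbol class.

Finitely many Duhamel iterations solve the equation up to $O(\hbar^M)$. They evaluate the coefficients only at real $J$ and at shifted angles. The result is therefore holomorphic in $\tau$ on a fixed rectangle containing $[-1,1]$ and $[-i,i]$.

Denote the evolved pair of symbols by $\mathbf e_\tau$, and its quantization by $(X_\tau,Y_\tau)$. Then

$$\mathbf e_\tau=(e^{iq},e^{ip})\circ\Psi_\tau+O(\hbar),\qquad\Psi_\tau(\theta,J)=\big(\theta+\tau w_j'(J)\nu(J),\,J\big),$$

with $\Psi_\tau$ the identity outside the layers. The operators $X_\tau^{\pm1}$ and $Y_\tau^{\pm1}$ are uniformly bounded.

For $\tau\in[0,-i]$ we have, on the torus,

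$$|\mathbf e_\tau(x)-\mathbf e_\tau(x')|\ge c\,|x-x'|.\tag{6}$$

It suffices to prove this for $\Psi_\tau$. By (c) and compactness, $\Psi_\tau(x)-\Psi_\tau(x')\to0$ implies $x-x'\to0$, so we may work in one chart. If the points do not lie in two different layers, $\Psi_\tau$ preserves their coordinates $\mathrm{Re}\,\theta$ and $J$. If they do, then $|D|\ge(1+\varepsilon)\delta$. By (4), the $J$ coordinates of the images then differ by at least $c|D|$, while the difference in $\mathrm{Re}\,\theta$ changes by $O(D)$. This proves (6).

Since $N$ is even, $U$ commutes with the momentum translation $X^N$. On the Bloch fibre $X^N=e^{i\kappa}$ we obtain $N\times N$ matrices $X(\kappa)=e^{i\kappa/N}X(0)$, $Y$, and

$$U(\kappa)=F\exp\big[iK\big(X(\kappa)+X(\kappa)^{-1}\big)/2\hbar\big].$$

For every complex $\kappa$ they satisfy

$$YX=e^{i\hbar}XY,\qquad U^{-1}YU=E(X)Y,\qquad U^{-1}XU=e^{i\hbar/2}XE(X)Y,\tag{7}$$

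where $E(e^{iq})=\exp[iK(\cos(q+\hbar)-\cos q)/\hbar]$.

Fix a real $\kappa$ and put $\kappa_\tau=\kappa+\tau S_\hbar/\hbar$. For real $\tau$, Eq. (5) shows that the triple $(X_\tau,Y_\tau,U)$ on the fibre $\kappa$ is within $O(\hbar^M)$ of a unitary conjugate of $(X(\kappa_\tau),Y,U(\kappa_\tau))$. In particular, the spectra of all $U(\kappa)$ with real $\kappa$ lie within $O(\hbar^M)$ of that of $U(0)$.

It also follows that $(X_\tau,Y_\tau,U(\kappa))$ satisfies (7) up to $O(\hbar^M)$, and that

$$\ln\frac{\det X_\tau}{\det X(\kappa_\tau)}=O(\hbar^M),\qquad\ln\frac{\det Y_\tau}{\det Y}=O(\hbar^M).\tag{8}$$

These errors are holomorphic in $\tau$ and are $O(N)$ on the rectangle. By the two-constants theorem, the estimates extend to $\tau\in[0,-i]$, with $M$ reduced by a fixed factor.

### 2.4 From approximate to exact relations

Errors of order $\hbar^M$ are much larger than a tunneling amplitude. We remove them by using the rigidity of (7). The first step is the inequality

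$$\|Z\|\le N^2\big(\|[X_\tau,Z]\|+\|[Y_\tau,Z]\|\big)\qquad\text{if }\mathrm{Tr}\,Z=0 .\tag{9}$$

For a function $\phi(x,x')$ of two points of the torus, put $\mathcal L(\phi)Z=\sum\hat\phi_{mm'}T_mZT_{m'}$, where the $T_m$ are the Weyl operators. Summing Fourier series gives $\|\mathcal L(\phi)\|\le C\|\phi\|_{C^5}$. It also gives the usual composition formula, with second-order remainder $O(\hbar^2\|\phi\|_{C^7}\|\psi\|_{C^7})$.

Let $d_\tau=\mathbf e_\tau(x)-\mathbf e_\tau(x')$, so that $\mathcal L(d_\tau)Z$ is the pair of commutators in (9). Any $\phi$ vanishing on the diagonal can be written as $A\cdot d_\tau$, with a loss of $\hbar^{-C_k\gamma}$ and one derivative in $C^k$. For $|x-x'|\lesssim\hbar^{4\gamma}$, use Taylor's formula and invert the Jacobian of $\mathbf e_\tau$, whose determinant is bounded below. Elsewhere take $A=\phi\,\bar d_\tau/|d_\tau|^2$ and use (6). Join the two by a cutoff.

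Write $d_0=A\cdot d_\tau$. The composition formula gives

$$\mathcal L(d_0)=\mathcal L(A)\mathcal L(d_\tau)+\hbar\mathcal L(r)+O(\hbar^{2-C\gamma}).$$

Divide once more, $r=r_0(x)+B\cdot d_\tau$, to obtain

$$\mathcal L(d_0)Z=\mathcal L(A+\hbar B)\mathcal L(d_\tau)Z+\hbar\,\mathrm{Op}(r_0)Z+O(\hbar^{2-C\gamma}\|Z\|).$$

Setting $Z=1$ shows that $\hbar\,\mathrm{Op}(r_0)=O(\hbar^{2-C\gamma})$. For traceless $Z$, averaging over conjugation by all $X^aY^b$ gives $\|Z\|\le N(\|[X,Z]\|+\|[Y,Z]\|)$. The constant $C$ in the exponents is absolute, so choosing $C\gamma<1$ proves (9).

We next claim that for each $\tau\in[0,-i]$ there is an invertible $G$ such that

$$X'=GX(\kappa_\tau)G^{-1},\qquad Y'=GYG^{-1}$$

lie within $\hbar^{M/2}$ of $X_\tau$ and $Y_\tau$. This holds at $\tau=0$. Advance $\tau$ by at most $\hbar^{M/2}$, keeping $G$ fixed, and write $X_\tau=(1+u)X'$ and $Y_\tau=(1+v)Y'$. Then $u,v=O(\hbar^{M/2})$.

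Let $\alpha_1,\alpha_2$ be conjugation by $X',Y'$, and put

$$\partial_0Z=\big((1-\alpha_1)Z,(1-\alpha_2)Z\big),\qquad\partial_1(u,v)=(1-\alpha_2)u-(1-\alpha_1)v .$$

Both $\alpha_i$ are diagonal in the basis $X'^aY'^b$, and only the identity is fixed by both. Hence $\ker\partial_1=\mathrm{im}\,\partial_0$ on traceless matrices. By (9), $\partial_0$ has a left inverse of norm at most $N^C$. The transpose of $\partial_1$ under the trace pairing equals $\partial_0$ up to bounded invertible factors, so $\partial_1$ has a right inverse of norm at most $N^C$.

The first relation in (7) gives $\partial_1(u,v)=O(\hbar^M)$, and (8) shows that the traces of $u$ and $v$ are $O(N\hbar^M)$. Thus $(u,v)=\partial_0Z+O(N^C\hbar^M)$ with $\|Z\|\le N^C\hbar^{M/2}$. Replacing $G$ by $(1+Z)G$ reduces the distance to $O(N^C\hbar^M)\le\hbar^{M/2}$. This proves the claim.

Now put $U'=GU(\kappa_\tau)G^{-1}$. It satisfies (7) exactly with $X',Y'$, while $U(\kappa)$ does so approximately. By (9), $U'U(\kappa)^{-1}$ is nearly scalar. Its determinant is $1$, because $\mathrm{Tr}\,X^{\pm1}=0$. Therefore

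$$GU(\kappa_\tau)G^{-1}=c\,U(\kappa)+O(\hbar^{M/3}),\qquad c^N=1,\qquad\|G\|\,\|G^{-1}\|\le e^{C/\hbar}.\tag{10}$$

For the last bound, expand any matrix of norm one in the basis $X(\kappa)^aY^b$ with $0\le a,b<N$. The coefficients are at most $1$, and each basis element has norm at most $C^{2N}$ after conjugation by $G$.

### 2.5 The upper bound on the transmission

Exclude those $\varphi$ for which $e^{-i\varphi}$ lies within $\hbar^3$ of an eigenvalue of $U(0)$ times an $N$th root of unity. The excluded set has measure $O(\hbar)$.

For all other $\varphi$, Eq. (10) bounds $(1-e^{i\varphi}U(\kappa))^{-1}$ by $e^{C/\hbar}$ throughout $-S_\hbar/\hbar\le\mathrm{Im}\,\kappa\le0$. Shifting $\kappa$ to the lower edge amounts to conjugating by $e^{S_\hbar p/2\pi\hbar}$. Hence

$$T_L(\varphi)\le e^{(C-S_\hbar L)/\hbar}.\tag{11}$$

On the excluded set we use $T_L\le1$. Raising (10) to a power $t\le\hbar^{-M/3}$ gives the bound (11) for $\mathcal A_L(t)$ as well. Together with (5), this proves the left inequality of the theorem.

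## 3 Coupling across the barrier

We shall show that $s\le S(L+1)$ whenever $s>0$ and, along some sequence $\hbar\to0$,

$$\mathcal A_L(t)\le e^{-s/\hbar}\quad\text{for each fixed }t\text{ and all sufficiently small }\hbar .\tag{12}$$

This gives the right inequality of the theorem in the time domain.

It also gives it for $T_L$. For unit vectors $a,b$ in the ranges of $\Pi_0,\Pi_L$, the function $f(z)=\langle b|(1-zU)^{-1}|a\rangle$ is the Cauchy transform of a measure of total variation at most one. It therefore lies in the Hardy space $H^{1/2}$ with a universal bound [19]. The Poisson inequality for $\ln|f|$ and Cauchy's formula then give

$$\mathcal A_L(t)\le C_r\,r^{-t}\langle T_L\rangle_g^{(1-r)/(1+r)},\qquad0<r<1 .$$

Thus $\langle T_L\rangle_g\le e^{-s_1/\hbar}$ implies (12) for every $s<s_1$.

### 3.1 Interference between pathways

The smallness in (12) might be due to cancellations, which small translations between the kicks would destroy. We show that this does not happen, at a rate that is uniform in the number of kicks.

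For $T=X^me^{ibp}$, with $m$ an integer and $b$ real, write $|T|=|m|+|b|$. For $B=\sum c_TT$, put $\|B\|_\lambda=\sum|c_T|e^{\lambda|T|}$. Conjugation by $F$ shears the labels $(m,b)$. Conjugation by $Q$ multiplies $T$ by a function bounded by $e^{K|b|\cosh y}$ on $|\mathrm{Im}\,q|\le y$. Hence, uniformly in $\hbar$,

$$\|U^{\pm1}BU^{\mp1}\|_\lambda\le C\|B\|_{\lambda'},\qquad\|TBT^{-1}-B\|_\lambda\le\hbar|T|\,\|B\|_{\lambda+1},\tag{13}$$

where $\lambda'$ depends only on $\lambda$ and $K$.

For $m\in\mathbb Z^t$ and $a\in\mathbb R^t$, let $Q_j$ be multiplication by $(X^{m_j}Q)(q+\hbar a_j)$, and define

$$\mathcal B(m,a)=\Pi_{L+1}\,FQ_t\cdots FQ_1\,\Pi_0 .$$

Below, $|m|$ and $|a|$ are $\ell^1$ norms. For fixed $t$, call a pair $(r,\rho)$ with $0<r<s$ *admissible* if, for all sufficiently small $\hbar$ in the sequence,

$$\|\mathcal B(m,a)\|\le\exp\big[-r/\hbar+\rho(|m|+|a|)\big]\quad\text{for all }m,a .$$

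**Proposition.** *There is $\rho_0$, depending only on $K$ and $s$, such that $((1-2/\rho)s,\rho)$ is admissible for every $\rho\ge\rho_0$ and every $t$.*

*Proof.* First, each $r<s$ is admissible with some $\rho$ that depends on $t$. The product between the projectors equals $U^tV$. Here $V$ consists of at most $|m|+2|a|+2t$ factors $U^{-j}TU^j$ with $|T|\le1$. By (13), each factor has norm at most $C_t$ after conjugation by $e^{sp/\hbar}$. Splitting $V\Pi_0$ at $p=2\pi$ gives

$$\|\mathcal B(m,a)\|\le\mathcal A_L(t)+e^{-2\pi s/\hbar}\,C_t^{\,|m|+2|a|+2t}.$$

We now show, for $\rho\ge\rho_0$, that

$$(r,\rho)\text{ admissible}\ \Longrightarrow\ (r',\rho/2)\text{ admissible for all }0<r'<(1-1/\rho)r .\tag{14}$$

Since $\|\mathcal B\|\le1$, we may take $\rho_0\ge10s$ and assume $\hbar(|m|+|a|)\le1/5$.

*Step 1: complex translations.* Let $m\in\{0,1\}^t$, and let $b\in\mathbb C^t$ satisfy $\hbar|b|\le1/(2\rho)$. Consider

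$$z\mapsto\mathcal B(m,\,a+\mathrm{Re}\,b+z\,\mathrm{Im}\,b)$$

on the upper half-disc of radius $2\rho$. On the diameter we use admissibility. On the semicircle, multiplying the norms of the kicks gives the bound $e^{2\rho(2K+1)|b|}$. The harmonic measure of the semicircle at $z=i$ is less than $1/\rho$. For $\rho\ge2K+1$, the two-constants theorem gives

$$\|\mathcal B(m,a+b)\|\le\exp\big[-(1-1/\rho)r/\hbar+\rho t+\rho|a|+3\rho^2|b|\big].$$

Cauchy's formula with radii $n_j/(3\rho^2)$ then yields, for $\hbar|n|\le1$,

$$\|\partial_a^n\mathcal B(m,a)\|\le(C_\rho N)^t\,(3\rho^2)^{|n|}\,e^{-(1-1/\rho)r/\hbar+\rho|a|}.\tag{15}$$

*Step 2: the kick.* Put $k_m=X^mQ$ and $D=-i\hbar\partial_q$. Differentiation gives the Bessel recurrence

$$k_{m+1}-k_{m-1}=\frac{2i}{K}(\hbar m-D)k_m .$$

As in Lommel's reduction, $k_m=P_0(D)k_0+P_1(D)k_1$, with polynomials of degree at most $|m|$. Weight the modulus of each coefficient of $D^n$ by $(3\rho^2)^n$. For $\hbar|m|\le1$, the recurrence bounds the weighted sum by $e^{\rho'|m|}$, where

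$$\rho'=\ln\big[1+2(1+3\rho^2)/K\big].$$

On the $j$th kick, $D$ acts as $-i\partial_{a_j}$. Thus (15) implies, for all $m$ with $\hbar|m|\le1$,

$$\|\mathcal B(m,a)\|\le(C_\rho N)^t\exp\big[-(1-1/\rho)r/\hbar+\rho|a|+\rho'|m|\big].\tag{16}$$

*Step 3: the free flight.* For an integer $l$, up to a phase,

$$Fe^{ilp}=X^lFX^{-l}.\tag{17}$$

This converts the integer parts of the $a_j$ into changes of $m$. At the two ends, $e^{ilp}$ commutes with the projectors and drops out of the norm. Hence $\|\mathcal B(m,a)\|=\|\mathcal B(m',a')\|$, with $a'\in[0,1)^t$ and $|m'|\le|m|+4|a|+4t$.

Apply (16) to $(m',a')$. Since $4\rho'\le\rho/2$ for large $\rho$, and powers of $N$ are absorbed by $r'<(1-1/\rho)r$, we obtain (14).

Finally, start at $2^n\rho$ with $n$ large enough for the given $t$, and apply (14) $n$ times. The exponent is multiplied by $\prod_{k=1}^n(1-2^{-k}/\rho)\ge1-1/\rho$, whatever $n$ is. ∎

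Fix $\rho\ge\rho_0$ and put $s'=(1-2/\rho)s$. For a *word* $W=T_tU\cdots T_1U$, write $|W|=\sum|T_j|$. By (17), $\Pi_{L+1}W\Pi_0$ has the norm of some $\mathcal B(m,a)$ with $a\in[0,1)^t$ and $|m|\le2|W|+2t$. The Proposition bounds it by $C_te^{-s'/\hbar+2\rho|W|}$.

We now make $p$ periodic with period $4\pi(L+1)$. The Hilbert space becomes finite-dimensional, and we allow the Weyl operators with $b\in\mathbb Z/(2L+2)$. Let $|0\rangle$ and $|1\rangle$ have momenta $0$ and $2\pi(L+1)$. Then

$$|\langle1|W|0\rangle|\le C_t\,e^{-s'/\hbar+2\rho|W|}.\tag{18}$$

Indeed, this amplitude is a sum over the images of $|1\rangle$ on the cylinder. Distant images are controlled by $|\langle p|W|0\rangle|\le e^{(Ct-|p|)/\hbar+|W|}$. The boundedly many others are controlled by the Proposition and parity.

### 3.2 A classical constant of motion

Put $\lambda=2\rho+1$ and

$$R=e^{-2s'/\hbar}+\sum_{t\ge1}e^{-2t\eta/\hbar}\sum_{W\text{ of length }t}e^{-2\lambda|W|}\,W|0\rangle\langle0|W^* .$$

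For fixed $\eta>0$ and small $\hbar$, we have $e^{-2s'/\hbar}\le R\le1$ and

$$TRT^*\le e^{2\lambda|T|}R,\qquad URU^*\le e^{2\eta/\hbar}R,\qquad\langle1|R|1\rangle\le C_\eta e^{-2s'/\hbar}.\tag{19}$$

The last bound uses (18) for $t\le s'/\eta+1$ and unitarity for larger $t$. We let $\eta\to0$ sufficiently slowly along the sequence.

Define now $H=-(\hbar/2)\ln R$, so that $0\le H\le s'$. Operator monotonicity of the logarithm gives

$$\|THT^*-H\|\le\lambda\hbar|T|,\qquad UHU^*\ge H-\eta .$$

Average $H$ over translations with a Fejér kernel of degree $d$. This changes it by $O(\ln d/d)$ and produces the quantization of a trigonometric polynomial of degree $d$. Along a subsequence, these polynomials converge for every $d$. Their limits are uniformly Lipschitz and converge uniformly to a function $w$. Thus $H$ has the symbol $w$, in the sense that $\limsup\|H-\mathrm{Op}\,g\|\le\sup|w-g|$ for smooth $g$.

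Egorov's theorem gives $w\circ\mathcal T^{-1}\ge w$. Since $\mathcal T$ preserves area, $w$ is invariant. Jensen's inequality, applied to $R\ge e^{-2\eta/\hbar}U|0\rangle\langle0|U^*$ and to (19), gives

$$\langle0|U^*HU|0\rangle\to0,\qquad\langle1|H|1\rangle\to s' .$$

Since $0\le w\le s'$, we have found a Lipschitz constant of motion with

$$w=0\ \text{ on }p=0,\qquad w=s'\ \text{ on }p=2\pi(L+1).\tag{20}$$

### 3.3 A Jensen inequality

Let $f=\sum_{j=0}^{n-1}f_j\circ\mathcal T^{-j}$, where the $f_j$ are trigonometric polynomials, and put

$$\hat f=\sum_jU^j\,\mathrm{Op}(f_j)\,U^{-j},\qquad\|f\|_*=1+\sum_j\|\mathrm{Op}f_j\|_{\lambda+1}.$$

We need a weighted bound on $\hat f$ that involves only $\|f\|_*$, because this quantity stays bounded under time averaging. For a small fixed $\delta>0$, modify the weight to

$$R'=e^{-\delta/\hbar}R+\sum_{W\text{ of length }n}e^{-2(\lambda+1)|W|}\,WRW^* .$$

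By (19), $U^nRU^{-n}\le R'\le e^{o(1/\hbar)}R$. So $H'=-(\hbar/2)\ln R'$ also has the symbol $w$. As before, $\|[H',T]\|\le(\lambda+1)\hbar|T|$.

The words with $\hbar|W|>\delta$ contribute at most $e^{-\delta/\hbar}R$ to $R'$. For any other word, write $W=W_1W_2$ with $W_1$ of length $j$. By (13),

$$U^j\,\mathrm{Op}(f_j)\,U^{-j}W=W_1B_WW_2,\qquad\|B_W-\mathrm{Op}f_j\|_{\lambda+2}\le C_f\delta .$$

Expand $B_W$ in Weyl operators and absorb each into the leftmost factor of $W_2$. The coefficient of $T$ differs from that in $\mathrm{Op}f_j$ by at most $C_f\delta e^{-(\lambda+2)|T|}$. For $\delta$ small enough, Minkowski's inequality in the sum over words gives

$$\hat fR'\hat f^*\le\|f\|_*^2\,R'+C_f\,e^{-\delta/\hbar}R .\tag{21}$$

Here the remaining part of $R'$ was treated with $\hat fR\hat f^*\le C_fR$.

The last term is negligible in trace. The operator $E=e^{-\delta/\hbar}R'^{-1/2}RR'^{-1/2}$ lies between $0$ and $1$. The eigenvalues of $R'^{-1/2}RR'^{-1/2}$ are at least $e^{-o(1/\hbar)}$, and their product is at most $1$. Only $o(N)$ of them can therefore exceed $e^{\delta/2\hbar}$, so $\mathrm{Tr}\,E=o(N)$.

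Choose levels $h_1<h_2$ whose level sets have zero area. Let $\Pi$ be the spectral projector of $H'$ on $(h_1,h_2)$, and let $\Omega=\{h_1<w<h_2\}$. For $a>0$, define on the range of $\Pi$

$$M_\zeta=\Pi\,e^{\zeta H'/\hbar}\hat f\,e^{-\zeta H'/\hbar}\,\Pi,\qquad\Phi(\zeta)=\ln\det(a^2+M_\zeta M_\zeta^*).$$

By the Cauchy–Binet formula, the determinant is a sum of real exponentials in $\zeta$ with nonnegative coefficients. Thus $\Phi$ is convex, and $\Phi'(0)\le\Phi(1)-\Phi(0)$.

In the normalized Hilbert–Schmidt norm, $\Pi$ is approximated by continuous functions of $H'$, and so has the symbol $1_\Omega$. This and (21) give

$$2\pi\hbar\,\Phi(0)\to\int_\Omega\ln(a^2+|f|^2),\qquad\limsup2\pi\hbar\,\Phi(1)\le\int_\Omega\ln(a^2+\|f\|_*^2).$$

The derivative is

$$\Phi'(0)=\frac2\hbar\,\mathrm{Re}\,\mathrm{Tr}\big(M_0^*(a^2+M_0M_0^*)^{-1}[H',\hat f]\big).$$

Since $[H',\hat f]/\hbar$ is bounded, the other factor may be approximated by $\mathrm{Op}\,g$ in the same norm, with $g$ smooth. For such $g$,

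$$2\pi\,\mathrm{Tr}\big(\mathrm{Op}(g)[H',\hat f]\big)=2\pi\,\mathrm{Tr}\big(H'[\hat f,\mathrm{Op}\,g]\big)\to i\int w\{f,g\}=i\int g\{w,f\}.$$

Applying this to both $f$ and $\bar f$, we obtain a purely classical inequality:

$$\left|\int_\Omega\frac{\mathrm{Im}(\bar f\{w,f\})}{a^2+|f|^2}\right|\le\frac12\int_\Omega\ln\frac{a^2+\|f\|_*^2}{a^2+|f|^2}.\tag{22}$$

### 3.4 Analyticity of the level curves

We use the structure theorem for compactly supported Lipschitz functions in the plane [20]. For almost every $h$, the level set $E_h=\{w=h\}$ has finite length, and $\nabla w$ exists and is nonzero at almost every one of its points. Each component is a point or a simple closed Lipschitz curve oriented by the Hamiltonian field of $w$. The point components have zero total length. By (20), the theorem applies to each half of our torus, viewed as a plane annulus.

For almost every $h\in(0,s')$, some component $\Gamma$ separates $p=0$ from $p=2\pi(L+1)$. On the cylinder, its image is again a component, and it meets $\Gamma$ because $\mathcal T$ has zero net flux. So $\mathcal T\Gamma=\Gamma$.

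The measure $d\ell/|\nabla w|$ on $\Gamma$ is invariant, and it is finite by the coarea formula. It therefore conjugates $\mathcal T$ to a rotation. By the twist property, different levels have different frequencies. Apart from countably many levels, $\Gamma$ is thus an invariant circle in the sense of Section 1.3.

Disintegrate the area as $\int\mu_h\,dh$ plus a part singular in $h$. For almost every $h$, $\mu_h$ is a finite invariant measure on $E_h$. Apply the coarea formula to (22) and differentiate in $h$, first for a countable dense set of $f$ and $a$, and then for all by continuity. Letting $a\to0$ gives, for every $f$ without zeros on $E_h$,

$$2\pi\,\big|\text{total winding number of }f\text{ on }E_h\big|\le\int\ln\frac{\|f\|_*}{|f|}\,d\mu_h .\tag{23}$$

It remains to choose an $f$ that sees one Fourier coefficient on $\Gamma$ and ignores the other components. Let $c_k\ne0$, with $k\ne0$, be a Fourier coefficient of $e^{iq(\theta)}$ on $\Gamma$. Given $\varepsilon>0$, choose a real trigonometric polynomial $v$ with zero $\theta$-average on $\Gamma$ and

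$$\int_{E_h\setminus\Gamma}|1-v|\,d\mu_h\le\varepsilon .$$

Form the time averages

$$\bar v=\frac1n\sum_{j<n}v\circ\mathcal T^{-j},\qquad g=\frac1n\sum_{j<n}\mathrm{Re}\big(e^{ijk\omega}e^{iq}\big)\circ\mathcal T^{-j}.$$

On $\Gamma$ they converge uniformly to $0$ and to $\mathrm{Re}(c_ke^{ik\theta})$. For large $n$, the function

$$f_1=\xi\bar v+g-z,\qquad0\le\xi\le1,\quad-|c_k|/2\le z\le|c_k|/2,$$

therefore changes sign at least $2|k|$ times on $\Gamma$. For almost every $z$ it has only finitely many zeros on $E_h$, since $E_h$ has finite length.

Choose a real trigonometric polynomial $P$ that is nonzero at these zeros, positive at those off $\Gamma$, and alternating at the successive sign changes on $\Gamma$. For $\eta>0$, the function $f=f_1+i\eta P$ winds at least $|k|$ times on $\Gamma$. On every other component it avoids the negative imaginary axis and does not wind. For small $\eta$ we have $\|f\|_*\le C_\varepsilon$, independently of $k$ and $n$.

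Insert $f$ in (23), use $|f|\ge|f_1|$, and average over $\xi$ and $z$. The $z$-average of $-\ln|f_1|$ is at most $\ln(1/|c_k|)+C$ everywhere. The $\xi$-average is at most $C$ wherever $\bar v\ge1/2$. By invariance and Markov's inequality, $\mu_h\{\bar v<1/2\}\le\mu_h(\Gamma)+2\varepsilon$. Hence

$$2\pi|k|\le\big(\mu_h(\Gamma)+2\varepsilon\big)\ln\frac1{|c_k|}+C_\varepsilon .$$

Both $e^{iq(\theta)}$ and $e^{-iq(\theta)}$ therefore extend to the strip of half-width $2\pi/(\mu_h(\Gamma)+2\varepsilon)$, and so does $q(\theta)$. Letting $\varepsilon\to0$ gives

$$\sigma(\Gamma)\,\mu_h(\Gamma)\ge2\pi .$$

Circles whose actions lie in an interval of length $\Delta I$ cover an area of at most $2\pi\Delta I$. Integrating over $h$, we find

$$2\pi s'\le\int_0^{s'}\sigma(\Gamma)\,\mu_h(\Gamma)\,dh\le2\pi\int_0^{2\pi(L+1)}\sigma\,dI=2\pi S(L+1).$$

As $\rho\to\infty$, $s'\to s$. This completes the proof of the theorem. ∎

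## 4 Consequences for the kicked rotor

### 4.1 Comparison with the resonance-assisted prescription

In Refs. [1,3], a resonance of high order $r$ changes the action by $r\hbar$, with a coupling of order $\exp(-r\Omega t_{\rm im})$. Here $\Omega t_{\rm im}$ is the imaginary angle of the nearest singularity of an integrable approximation. Multiplying such couplings and ignoring the energy denominators suggests the action $\int\Omega t_{\rm im}\,dI$. This heuristic is the closest precursor of Eq. (2).

The theorem makes it exact for the transmission problem, after two changes. The singularities are those of the true circles, which removes the choice of an integrable approximation. The integral also runs only over intact circles. Resonance zones, chaotic layers, partial barriers and nonanalytic circles add nothing to the action at order $1/\hbar$.

The geometric mean also describes a typical quasienergy. Combine the pointwise bound (11) with the right inequality in (3) and Markov's inequality. It follows that $-(\hbar/L)\ln T_L(\varphi)\to S$ in measure, as first $\hbar\to0$ and then $L\to\infty$.

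### 4.2 Dependence on the kick strength

The $k$th Lindstedt coefficient of $q(\theta)$ is a trigonometric polynomial of degree $k$, bounded by $(Ce^{2B})^k$, where $B$ is the Brjuno function of the rotation number [21]. Hence $\sigma\ge\ln(1/K)-2B-C$ whenever the right-hand side is positive.

Where this lower bound is at least $\frac12\ln(1/K)$, the circle is close to a straight line. Comparing trial functions as in Section 2.1(b), and using the uniform twist, shows that these circles account for all but $o(1)$ of the actions as $K\to0$. In the other direction, Section 2.1(a) gives $\sigma\le(1+o(1))\ln(1/K)$. Therefore

$$S=(2\pi+o(1))\ln(1/K),\qquad K\to0 .$$

For $K\ge63/64$ there are no invariant circles [22], so $S=0$. The transmission over any fixed number of cells is then not exponentially small in $1/\hbar$. Equation (2) gives the exponent over the whole range between these two regimes.

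## 5 Conclusion

The semiclassical action for coherent tunneling through the KAM barrier of the kicked rotor is the integral of the analyticity widths of its invariant circles. The result holds at every kick strength and uses only classical data. It requires no selection of resonances, no random-matrix model and no assumption about interference.

The theorem determines the exponent per cell, with $\hbar\to0$ taken before $L\to\infty$. It says nothing about prefactors or about the peaks and plateaus at finite $\hbar$, for which the prescription of Ref. [1] remains the practical tool.

It also leaves open the splitting of an individual island doublet. Step 3 of the Proposition uses the fact that the boundary projectors commute with translations in $q$, and the projector on an island eigenstate does not. Equations (1) and (2) suggest the exponent $2\int\sigma\,dI$ for two islands joined by a chaotic sea, with the integral taken over the circles of one island. That formula is not proved here.
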